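\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BA}{\mathsf{BA}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{{\mathfrak q_0}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title{Baumgartner's Axiom in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If all $\aleph_1$-dense sets of reals are isomorphic, then for every
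$n\ge 2$ any $\aleph_1$-dense subset of $\RR^n$ can be carried onto any
other by a homeomorphism of $\RR^n$. This was conjectured by Stepr\=ans
and Watson. We prove it by identifying, in ZFC, the least $\kappa$ for
which the corresponding statement about $\kappa$-dense subsets of $\RR^n$
fails: it is the least size of a set of reals that is not a Q-set.
The answer is the same for manifolds of dimension at least two and for
the Cantor and Baire spaces. Examples show that the hypothesis
$\kappa<\fp$ of the earlier theorems is not necessary, while the
restriction on the dimension is.
\end{abstract}

\section{Introduction}

Baumgartner \cite{Ba} discovered that Cantor's theorem on countable dense
linear orders can consistently be lifted to the first uncountable
cardinal. Call a subset of a space \emph{$\kappa$-dense} if it meets every
non-empty open set in exactly $\kappa$ points. Baumgartner's axiom $\BA$,
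which he obtained by c.c.c.\ forcing, says that any two $\aleph_1$-dense
sets of reals are order isomorphic. Such an isomorphism extends to a
homeomorphism of the line, and this suggests a version of the axiom for an
arbitrary space $Z$. Let $\BA_\kappa(Z)$ say that any $\kappa$-dense subset
of $Z$ can be carried onto any other by a homeomorphism of $Z$.

Stepr\=ans and Watson \cite{SW} proved $\BA_\kappa(Z)$ for $\kappa<\fp$
when $Z$ is a Euclidean space or a compact manifold of dimension at least
two. Baldwin and Beaudoin \cite{BB} obtained the corresponding result for
the Cantor and Baire spaces. On the other hand, Abraham and Shelah
\cite{AS} showed that $\BA$ does not follow from Martin's axiom and the
negation of CH. Thus $\BA_{\aleph_1}(\RR^n)$ does not imply $\BA$ when
$n\ge2$. Stepr\=ans and Watson conjectured that the implication in the
other direction holds.

Two consequences of $\BA$ pointed this way. It implies
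$2^{\aleph_0}=2^{\aleph_1}$, by Abraham, Rubin and Shelah \cite{ARS}, and
$\fb>\aleph_1$, by Todor\v cevi\'c \cite{To}. The closest recent work is
that of Switzer \cite{Sw1,Sw2}, where the conjecture is recorded as open.
In \cite{Sw1} he studies a weakening $\BA^-_\kappa(Z)$, proposed by Medini,
which asks only that any two $\kappa$-dense subsets of $Z$ be homeomorphic
as spaces. By results of Medini and Switzer given there, the weakening
already has both of these consequences. Switzer asks whether it is really
weaker when $Z$ is the Cantor or the Baire space.

A set of reals is a \emph{Q-set} if each of its subsets is relatively
$F_\sigma$. Let $\fq$ be the least size of a set of reals that is not a
Q-set. It is classical that $\fp\le\fq\le\fb$; see \cite{Br}. Our main
result, Theorem~\ref{main}, shows that for all the spaces named above other
than the line, $\fq$ is the least $\kappa$ at which $\BA_\kappa(Z)$ fails.
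It also shows that $\BA^-_\fq(Z)$ fails for every perfect Polish space,
including the line. Hence, for each $n\ge2$,
\[
\BA\ \Longrightarrow\ \fq>\aleph_1\ \Longleftrightarrow\
\BA_{\aleph_1}(\RR^n)\ \Longleftrightarrow\
\BA_{\aleph_1}(2^\omega)\ \Longleftrightarrow\
\BA^-_{\aleph_1}(2^\omega).
\]
This proves the conjecture, shows that $\BA_{\aleph_1}(\RR^n)$ is the same
statement for all $n\ge2$, and answers Switzer's question at $\aleph_1$.
The first implication strengthens both of the consequences of $\BA$ just
mentioned.

The plan for building homeomorphisms resembles one in the paper of Laskowski and
Shelah on forcing isomorphism. In \cite[Theorem~5.2]{LS} they show that two
homogeneous linear orders which Cohen forcing makes isomorphic are
isomorphic already. The forcing leaves countably many partial isomorphisms
in the ground model. These contradict one another, but homogeneity allows
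each in turn to be repositioned so that it fits the approximation built so
far, and the union of the approximations is an isomorphism. We use a similar
scheme to remove the forcing from the theorem of Stepr\=ans and Watson.
The Q-set property supplies the countably many partial maps, now with
compact domains. The repositioning is done with two shears, a device that
goes back to Klee \cite{Kl}. Near the part already fixed we use
increasingly small pieces, as in the extension theorem of Knaster and
Reichbach \cite{KR} and the later classification of homogeneous
zero-dimensional spaces (see \cite{vE}).

For the converse, given $S\subseteq X$, we map $X$ into a set of codes, each
of which describes $S$ correctly on a small part of $X$. A point may be sent
to a code that is wrong about it. We repeat the attempt $\omega$ times, in
such a way that each failure lowers an ordinal attached to the point. So
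every point is eventually described correctly, and $S$ is relatively Borel.

The last section contains examples. The first shows that
$\BA_{\aleph_1}(\RR^n)$ does not imply $\fp>\aleph_1$. We then determine,
for all $\kappa$, when a stronger form of the axiom holds. The final example
concerns the line and manifolds with boundary.

Only elementary descriptive set theory is needed, and \cite{Ke} is our
reference for it. The cardinals $\fp$ and $\fb$ are the pseudointersection
and bounding numbers, and $\fc=2^{\aleph_0}$. All spaces are separable and
metrizable, perfect spaces and manifolds are non-empty, and $\kappa$ always
denotes an infinite cardinal with $\kappa\le\fc$.

\section{Q-sets and compact sets}

Here we collect the facts that let us pass from small sets to Borel sets,
and from Borel sets to compact sets. They are classical, but the proofs are
short enough to include.

\begin{lemma}\label{cover}
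Let $E$ be a Borel subset of a Polish space and let $S\subseteq E$ with
$|S|<\fb$. Then $S$ is covered by countably many compact subsets of $E$.
\end{lemma}

\begin{proof}
We may assume $E\ne\emptyset$. Take a continuous surjection
$f:\omega^\omega\to E$ and choose one preimage of each point of $S$. Some
$g$ eventually dominates all the chosen points. The set
$\{x:x\le^*g\}$ is $\sigma$-compact, and so is its image under $f$.
\end{proof}

A space is a \emph{$\lambda$-set} if each of its countable subsets is
$G_\delta$ in it. This property passes to subspaces, and every Q-set has it.

\begin{lemma}[Rothberger]\label{roth}
There are $X,Y\subseteq2^\omega$ of size $\fb$ such that $Y$ is a
$\lambda$-set and $X$ is not. In particular $\aleph_1\le\fq\le\fb$.
\end{lemma}

\begin{proof}
Identify $\omega^\omega$ with $2^\omega\setminus D$, where $D$ is countable
and dense. Let $Y=\{f_\alpha:\alpha<\fb\}$ be unbounded and
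$<^*$-increasing. A countable subset of $Y$ lies in some
$Y_\beta=\{f_\alpha:\alpha<\beta\}$ with $\beta<\fb$. It is $G_\delta$ in
$Y_\beta$ by Lemma~\ref{cover}, and $Y_\beta$ is $G_\delta$ in $Y$ because
$Y\setminus Y_\beta=\{f\in Y:f_\beta\le^*f\}$. So $Y$ is a $\lambda$-set.

Let $X=Y\cup D$. If $D$ were $G_\delta$ in $X$, then $Y$ would be covered by
countably many compact subsets of $\omega^\omega$, and so would be bounded.
\end{proof}

\begin{lemma}\label{borel}
Let $S$ be a subset of a Polish space $Z$.
\begin{enumerate}
\item If $|S|<\fc$, then $S$ is contained in a zero-dimensional Borel subset
of $Z$. In particular, $S$ embeds in $2^\omega$.
\item If $|S|<\fq$, then every function from $S$ into a non-empty Polish
space extends to a Borel function on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) About each point of a countable dense set, choose spheres that miss $S$
and whose radii form a countable dense subset of $(0,\infty)$. On the
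complement of all these spheres the corresponding balls give a clopen base.

(2) By (1), $S$ is homeomorphic to a set of reals of size less than $\fq$.
So all of its subsets are relatively Borel, and every function on $S$ is
Borel measurable. By Kuratowski's theorem \cite[12.2]{Ke}, a Borel
measurable function from a subspace into a non-empty Polish space has a
Borel extension to the whole space.
\end{proof}

It costs nothing to construct homeomorphisms that respect a partition of
the dense sets, so we name this stronger property as well.

\begin{defn}
Let $Z$ be a perfect Polish space. A \emph{$\kappa$-system} in $Z$ is a
sequence $\langle A_i:i<\kappa\rangle$ of pairwise disjoint countable dense
subsets of $Z$. The statement $\BA^+_\kappa(Z)$ says that for any two
$\kappa$-systems $\langle A_i\rangle$ and $\langle B_i\rangle$ there is a
homeomorphism $h$ of $Z$ with $h(A_i)=B_i$ for all $i<\kappa$.
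\end{defn}

\begin{lemma}\label{partition}
Every $\kappa$-dense subset of a perfect Polish space $Z$ is the union of a
$\kappa$-system. Hence $\BA^+_\kappa(Z)$ implies $\BA_\kappa(Z)$, which
implies $\BA^-_\kappa(Z)$.
\end{lemma}

\begin{proof}
Let $A$ be $\kappa$-dense and let $\{U_m:m\in\omega\}$ be a base of
non-empty open sets. List $\kappa\times\omega$ in order type $\kappa$ and
recursively choose distinct points $a_{i,m}\in A\cap U_m$. Put $a_{i,m}$
into $A_i$, and distribute the remaining points of $A$, at most one to each
$A_i$.
\end{proof}

\section{Shear constructions}

This section contains the construction of the homeomorphisms, for a space
that is given as a product of two groups. \emph{For the whole section,
$G$ and $H$ are either two non-zero separable real Banach spaces or two
perfect zero-dimensional abelian Polish groups, and $Z=G\times H$. We fix
$\kappa<\fq$ and $\kappa$-systems $\langle A_i\rangle$ and
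$\langle B_i\rangle$ in $Z$, with unions $A$ and $B$. We assume that the
projection $\pi_G$ is injective on $A$ and that $\pi_H$ is injective on $B$.}

Give $G$ and $H$ complete invariant metrics, using the norms in the Banach
case, and write $\|x\|$ for the distance from $x$ to $0$. Let $d$ be the sum
metric on $Z$. The two cases have the following property in common.
\begin{quote}
$(*)$ Let $u$ be a continuous function from a compact subset of one of the
two groups into the other, with $\|u(x)\|<\eps$ for all $x$. Then $u$ has a
continuous extension to the whole group satisfying the same inequality.
\end{quote}
For Banach spaces this follows from Dugundji's theorem \cite{Du}, by which a
continuous map from a closed subset of a metric space into a normed space
extends to a continuous map into the convex hull of its range. In the
zero-dimensional case, every non-empty closed set is a retract
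\cite[7.3]{Ke}. If the domain of $u$ is empty we take the zero function.

\begin{defn}
For continuous $\varphi:G\to H$ and $\psi:H\to G$, let $h_{\varphi,\psi}$ be
the shear $(x,y)\mapsto(x,y+\varphi(x))$ followed by the shear
$(x,y)\mapsto(x+\psi(y),y)$.
\end{defn}

Each $h_{\varphi,\psi}$ is a homeomorphism of $Z$, and
\begin{equation}\label{graph}
h_{\varphi,\psi}(x,y)=(x',y')
\quad\Longleftrightarrow\quad
\varphi(x)=y'-y\ \text{ and }\ \psi(y')=x'-x.
\end{equation}
Note the symmetry in (\ref{graph}). If we exchange $G$ with $H$ and $A$ with
$B$, then our standing assumptions are preserved, and
$h_{\varphi,\psi}^{-1}$ becomes $h_{-\psi,-\varphi}$.

The set $A$ is the graph of a function from $\pi_G(A)$ to $H$, and this
function has a Borel extension to $G$ by Lemma~\ref{borel}(2). Intersecting
the graph of the extension with the set given by Lemma~\ref{borel}(1), we
obtain a zero-dimensional Borel set $A^*\supseteq A$ on which $\pi_G$ is
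injective. In the same way, fix a zero-dimensional Borel set
$B^*\supseteq B$ on which $\pi_H$ is injective. Since $G$ and $H$ are
perfect, neither set has an interior point. So their compact subsets are
nowhere dense in $Z$.

\begin{defn}
An \emph{approximation} is a homeomorphism $p$ from a compact subset of
$A^*$ onto a compact subset of $B^*$ such that, for all $z\in\dom p$ and
$i<\kappa$,
\[
z\in A_i\quad\Longleftrightarrow\quad p(z)\in B_i .
\]
A compact set $K\subseteq A^*$ is \emph{movable} if for every non-empty open
$U\subseteq Z$ there is an approximation with domain $K$ and range contained
in $U$.
\end{defn}

The restriction of an approximation to a compact set is an approximation,
so compact subsets of movable sets are movable. The next lemma provides the
countably many pieces from which the homeomorphism will be assembled.

\begin{lemma}\label{movable}
$A$ is covered by countably many movable sets.
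\end{lemma}

\begin{proof}
Let $\{U_m:m\in\omega\}$ be a base of non-empty open subsets of $Z$. Each
$B_i\cap U_m$ is infinite, so there is an injection $f_m:A\to B\cap U_m$
with $f_m(A_i)\subseteq B_i$ for all $i$. Add an isolated point $\infty$ to
$Z$. Define $g_m:B\to Z\cup\{\infty\}$ to be $f_m^{-1}$ on $f_m(A)$ and
$\infty$ on the rest of $B$. By Lemma~\ref{borel}(2), $f_m$ and $g_m$ have
Borel extensions $\tilde f_m:Z\to Z$ and $\tilde g_m:Z\to Z\cup\{\infty\}$.
Put
\[
E_m=\{(z,w)\in A^*\times(B^*\cap U_m):
\tilde f_m(z)=w\text{ and }\tilde g_m(w)=z\}.
\]
This is a Borel set, and it is the graph of an injective function extending
$f_m$. Suppose $(z,w)\in E_m$. If $z\in A$, then $w=f_m(z)$. If $w\in B$,
then $g_m(w)=z\ne\infty$, so $z\in A$ and again $w=f_m(z)$. It follows that
$z\in A_i$ if and only if $w\in B_i$. A function with compact graph is
continuous, so every compact subset of $E_m$ is the graph of an
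approximation.

Now consider the Borel set
\[
E=\{(z,\langle w_m:m\in\omega\rangle)\in Z\times Z^\omega:
(z,w_m)\in E_m\text{ for all }m\}.
\]
It contains $(a,\langle f_m(a):m\in\omega\rangle)$ for each $a\in A$. As
$|A|<\fq\le\fb$, Lemma~\ref{cover} covers these points by countably many
compact sets $C\subseteq E$. The first projections of these sets cover $A$.
If $K$ is the first projection of $C$, then projecting $C$ to the
coordinates $(z,w_m)$ gives an approximation with domain $K$ and range in
$U_m$. So $K$ is movable.
\end{proof}

A movable set may overlap the domain of the approximation that we have
reached. It is important that all the rest of it be absorbed in a single
step, since otherwise a point of $A$ could be postponed forever.

\begin{lemma}[Absorption Lemma]\label{absorb}
Suppose that $h_{\varphi,\psi}$ extends an approximation $p$, that $K$ is
movable, and that $\eps>0$. Then there are an approximation $p'\supseteq p$
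with domain $\dom p\cup K$ and continuous functions $\varphi',\psi'$,
uniformly within $\eps$ of $\varphi,\psi$, such that $h_{\varphi',\psi'}$
extends $p'$.
\end{lemma}

\begin{proof}
Write $h=h_{\varphi,\psi}$. For $z=(x,y)$ and $w=(x',y')$, let
\[
u(z,w)=y'-y-\varphi(x),\qquad v(z,w)=x'-x-\psi(y').
\]
By (\ref{graph}), both vanish when $w=h(z)$. Let $O$ be the set of pairs
$(z,w)$ satisfying
\[
\|u(z,w)\|<\eps,\qquad \|v(z,w)\|<\eps,\qquad d(w,h(z))<d(z,\dom p),
\]
where the last condition is omitted if $p$ is empty. Then $O$ is open, and
$(z,h(z))\in O$ whenever $z\notin\dom p$. As $K$ is zero-dimensional, each
point of $K\setminus\dom p$ has a neighborhood $K'\subseteq K\setminus\dom p$,
clopen in $K$, such that $K'\times U\subseteq O$ for some non-empty open
$U$. Take a countable subcover and make it disjoint. This partitions
$K\setminus\dom p$ into sets $K_j$ ($j\in\omega$), clopen in $K$ and possibly
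empty, for which there are non-empty open sets $U_j$ with
$K_j\times U_j\subseteq O$.

Recursively choose approximations $q_j$ with domain $K_j$ and with
\[
\ran q_j\subseteq U_j\setminus\Bigl(\ran p\cup\bigcup_{l<j}\ran q_l\Bigr).
\]
This is possible because $K_j$ is movable and the set removed from $U_j$ is
compact and nowhere dense. Let $p'=p\cup\bigcup_jq_j$. It is an injection
from the compact set $\dom p\cup K\subseteq A^*$ into $B^*$, and $z\in A_i$
if and only if $p'(z)\in B_i$. Each $K_j$ is open in $\dom p'$, so $p'$ is
continuous at the points of $K_j$. It is also continuous at the points of
$\dom p$, because $h$ is continuous and
\[
d(p'(z),h(z))\le d(z,\dom p)\qquad\text{for all }z\in\dom p'.
\]
A continuous injection on a compact set is a homeomorphism onto its range.
Thus $p'$ is an approximation.

It remains to correct the shears. Since $\dom p'$ is a compact subset of
$A^*$, the projection $\pi_G$ maps it homeomorphically onto a compact subset
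of $G$. Likewise $\pi_H$ is a homeomorphism on $\ran p'$. So the formulas
\[
\hat u(\pi_G(z))=u(z,p'(z)),\qquad
\hat v(\pi_H(p'(z)))=v(z,p'(z))\qquad(z\in\dom p')
\]
define continuous functions on compact subsets of $G$ and of $H$. Their
values are $0$ for $z\in\dom p$, and lie within $\eps$ of $0$ for the other
$z$, by the definition of $O$. Extend them by $(*)$, and put
$\varphi'=\varphi+\hat u$ and $\psi'=\psi+\hat v$. If $p'(x,y)=(x',y')$, then
$\varphi'(x)=y'-y$ and $\psi'(y')=x'-x$. By (\ref{graph}),
$h_{\varphi',\psi'}$ extends $p'$.
\end{proof}

\begin{lemma}\label{shear}
For every $\eps>0$ there are continuous $\varphi$ and $\psi$, all of whose
values are at distance at most $\eps$ from $0$, such that
$h_{\varphi,\psi}(A_i)=B_i$ for every $i<\kappa$.
\end{lemma}

\begin{proof}
Lemma~\ref{movable} gives movable sets $K_0,K_1,\dots$ covering $A$. Its
symmetric form gives compact sets $L_0,L_1,\dots$ covering $B$, each of which
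can be added to the range of an approximation by the symmetric form of the
Absorption Lemma.

Start with $p_0=\emptyset$, $\varphi_0=0$ and $\psi_0=0$. Using the two forms
of the Absorption Lemma alternately, choose increasing approximations $p_k$
and continuous functions $\varphi_k,\psi_k$ such that
\begin{enumerate}
\item $h_{\varphi_k,\psi_k}$ extends $p_k$;
\item $K_j\subseteq\dom p_{2j+1}$ and $L_j\subseteq\ran p_{2j+2}$;
\item $\varphi_{k+1},\psi_{k+1}$ are uniformly within $\eps2^{-k-1}$ of
$\varphi_k,\psi_k$.
\end{enumerate}
The functions $\varphi_k$ and $\psi_k$ converge uniformly to continuous
functions $\varphi$ and $\psi$ with the required bound. Suppose that
$p_k(x,y)=(x',y')$. The equations on the right of (\ref{graph}) then hold for
$\varphi_l,\psi_l$ whenever $l\ge k$, so they hold for $\varphi,\psi$.
Therefore $h_{\varphi,\psi}$ extends $\bigcup_kp_k$. The domain of this union
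contains $A$ and its range contains $B$, so it maps each $A_i$ onto $B_i$.
\end{proof}

\section{The main theorem}

We can now determine where the axioms first fail.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $Z$ be a separable real Banach space of dimension at least two,
a manifold without boundary of dimension at least two, the Cantor space or
the Baire space. Then $\BA^+_\kappa(Z)$, and hence $\BA_\kappa(Z)$, holds for
every $\kappa<\fq$.
\item Every perfect Polish space has two $\fq$-dense subsets that are not
homeomorphic.
\end{enumerate}
\end{theorem}

\begin{remark}
When $Z=\RR^n$, the homeomorphism in (1) will be a composition of two shears
in suitable linear coordinates. So it preserves Lebesgue measure, and it can
be chosen uniformly as close to the identity as we wish.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Fix $\kappa<\fq$ and two $\kappa$-systems in $Z$, with unions $A$ and $B$.
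Note that $|A|=|B|=\kappa<\fc$.

Suppose first that $Z$ is a Banach space. Choose linear functionals $\ell_k$
($k\in\omega$) of norm at most one that separate points. For each $z\ne0$,
the power series $\sum_kt^k\ell_k(z)$ has only countably many zeros in
$(0,1)$. So for some $t\in(0,1)$ the functional $\ell=\sum_kt^k\ell_k$ is
injective on $A$. The hyperplane $\{\ell=1\}$ has $\fc$ points, and each line
through the origin meets it at most once. Pick $e$ in this hyperplane that is
not a multiple of a difference of two points of $B$. Then $Z$ is the product
of $G=\RR e$ and $H=\ker\ell$. The projection $\pi_G(z)=\ell(z)e$ is
injective on $A$, and $\pi_H$, whose kernel is $\RR e$, is injective on $B$.
Lemma~\ref{shear} gives the required homeomorphism $h$, and moreover
$\|h(z)-z\|\le2\eps$ for all $z$.

Next let $Z$ be the Cantor or the Baire space. Let $R$ be the ring of formal
power series in one variable over $\ZZ/2\ZZ$ or over $\ZZ$, respectively,
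with the product topology. Then $R$ is an integral domain of size $\fc$, and
we may identify $Z$ with $R\times R$. For distinct points $(x,y)$ and
$(x',y')$, at most one $r\in R$ satisfies $x+ry=x'+ry'$. So after moving $A$
by a suitable homeomorphism $(x,y)\mapsto(x+ry,y)$, we may assume that the
first projection is injective on $A$. After moving $B$ by a suitable
homeomorphism $(x,y)\mapsto(x,y+sx)$, we may assume that the second
projection is injective on $B$. Now apply Lemma~\ref{shear} with $G=H=R$.

Finally, let $Z$ be a manifold of dimension $n\ge2$. Call an open set
$W\subseteq Z$ \emph{adjustable} if, for any two $\kappa$-systems
$\langle A_i\rangle$ and $\langle B_i\rangle$ in $Z$, some homeomorphism $g$
of $Z$ is the identity off $W$ and satisfies $g(A_i)\cap W=B_i\cap W$ for all
$i$. We must show that $Z$ is adjustable.

By a \emph{ball} we mean the image of the open unit ball under an open
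embedding of $\RR^n$ into $Z$. Identify $\RR^n$ with the open unit ball by
$\rho(z)=z/(1+\|z\|)$. If $\|z-z'\|\le1$, then
$\|\rho(z)-\rho(z')\|\le2/(1+\|z\|)$. So if a homeomorphism $h$ of $\RR^n$
moves no point by more than $1$, then $\rho h\rho^{-1}$ extends to a
homeomorphism of the closed unit ball that is the identity on the boundary.
The Banach case now shows that every ball is adjustable.

If $W_1$ and $W_2$ are adjustable, then so is $W_1\cup W_2$. Indeed, take
$g_1$ for $W_1$, and then take $g_2$ for $W_2$ and the systems
$\langle g_1(A_i)\rangle$ and $\langle B_i\rangle$. The set $g_2g_1(A_i)$
agrees with $B_i$ on $W_2$, and with $g_1(A_i)$ off $W_2$. Also, the union of
a discrete family of adjustable sets is adjustable, since the corresponding
homeomorphisms can be applied simultaneously. Choose a proper continuous
function $f:Z\to[0,\infty)$. For each $j\in\omega$, let $W_j$ be a finite
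union of balls with
\[
f^{-1}[j,j+1]\subseteq W_j\subseteq f^{-1}(j-\tfrac13,j+\tfrac43).
\]
The $W_j$ with $j$ even form a discrete family, and so do those with $j$ odd.
Thus $Z$ is the union of two adjustable sets.
\end{proof}

The proof of the second part rests on the following lemma. Recall that a
function is \emph{countable-to-one} if all of its fibers are countable.

\begin{lemma}[Coding Lemma]\label{coding}
Let $X\subseteq2^\omega$ have size $\fq$. Suppose that for every
$Y\subseteq2^\omega$ of size $\fq$ there is a countable-to-one Borel
measurable function from $X$ into $Y$. Then every subset of $X$ is relatively
Borel.
\end{lemma}

\begin{proof}
Fix $S\subseteq X$. Let $E\subseteq2^\omega\times2^\omega$ be a Borel set
whose sections $E_y=\{x:(y,x)\in E\}$ include all the $F_\sigma$ subsets of
$2^\omega$ \cite[22.3]{Ke}. By letting $E_y$ depend only on the even
coordinates of $y$, we may assume that every section occurs for $\fc$ values
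of $y$. Say that $y$ is \emph{correct on} $X'\subseteq X$ if
$E_y\cap X'=S\cap X'$. If $|X'|<\fq$, then $X'$ is a Q-set, so there are
$\fc$ points that are correct on $X'$.

We define functions $r_n:X\to\fq$ such that, for each $\beta<\fq$, the set
\[
X_{n,\beta}=\{x\in X:r_n(x)\le\beta\}
\]
has size at most $|\beta|+\aleph_0$. Note that this is less than $\fq$. Let
$r_0$ be any injection. Given $r_n$, recursively choose distinct points
$y_{n,\beta}$ ($\beta<\fq$) with $y_{n,\beta}$ correct on $X_{n,\beta}$. By
hypothesis there is a countable-to-one Borel measurable function
\[
g_n:X\to\{y_{n,\beta}:\beta<\fq\}.
\]
Let $s_n(x)$ be the $\beta$ for which $g_n(x)=y_{n,\beta}$, and put
\[
r_{n+1}(x)=\min\{r_n(x),s_n(x)\}.
\]
Then $X_{n+1,\beta}=X_{n,\beta}\cup\{x:s_n(x)\le\beta\}$, which has the
required size because $s_n$ is countable-to-one.

Fix $x\in X$. The ordinals $r_n(x)$ are non-increasing, so they are
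eventually constant. For all large $n$, therefore, $r_n(x)\le s_n(x)$. This
says that $x\in X_{n,s_n(x)}$, a set on which $g_n(x)$ is correct. So for all
large $n$ we have $x\in S$ if and only if $(g_n(x),x)\in E$. Hence
\[
S=\bigcup_{k\in\omega}\ \bigcap_{n\ge k}\{x\in X:(g_n(x),x)\in E\},
\]
and this is a Borel subset of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $Z$ be a perfect Polish space and suppose, towards a contradiction, that
any two $\fq$-dense subsets of $Z$ are homeomorphic. Let
$\{U_m:m\in\omega\}$ be a base of non-empty open sets. Recursively choose
embeddings $e_m:2^\omega\to U_m$ whose ranges are nowhere dense and pairwise
disjoint. For $X\subseteq2^\omega$, put $X^+=\bigcup_me_m(X)$. Each $e_m(X)$
is closed in $X^+$, and if $|X|=\fq$ then $X^+$ is $\fq$-dense.

The first claim is a case of Medini's extension, reported in \cite{Sw1}, of
Todor\v cevi\'c's theorem.

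\begin{claim}\label{c1}
$\fq<\fb$.
\end{claim}

\begin{proof}
Otherwise $\fq=\fb$. Take $X$ and $Y$ as in Lemma~\ref{roth}. If
$D\subseteq Y^+$ is countable, then each $e_m(Y)\setminus D$ is $F_\sigma$ in
the closed set $e_m(Y)$, so $Y^+\setminus D$ is $F_\sigma$ in $Y^+$. Thus
$Y^+$ is a $\lambda$-set. But $X^+$ is not, as it contains a copy of $X$.
So these two $\fq$-dense sets are not homeomorphic.
\end{proof}

\begin{claim}\label{c2}
If $X,Y\subseteq2^\omega$ have size $\fq$, then there is a countable-to-one
Borel measurable function $g:X\to Y$.
\end{claim}

\begin{proof}
Let $h:X^+\to Y^+$ be a homeomorphism. For each $x\in X$ there are unique
$m(x)\in\omega$ and $g(x)\in Y$ with $h(e_0(x))=e_{m(x)}(g(x))$. The sets on
which $m(x)$ is constant are closed in $X$, and $g$ is continuous and
injective on each of them.
\end{proof}

Now let $X$ be a set of reals of size $\fq$ that is not a Q-set. By
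Claim~\ref{c1} and Lemma~\ref{borel}(1), we may assume that
$X\subseteq2^\omega$. Let $S\subseteq X$. By Claim~\ref{c2} and the Coding
Lemma, $S=X\cap S'$ for some Borel $S'\subseteq2^\omega$. By Claim~\ref{c1}
and Lemma~\ref{cover}, there is a $\sigma$-compact set $F$ with
$S\subseteq F\subseteq S'$. Then $S=X\cap F$. As $S$ was arbitrary, $X$ is a
Q-set, which is the desired contradiction.
\end{proof}

\begin{corollary}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item Every set of reals of size $\aleph_1$ is a Q-set.
\item $\BA_{\aleph_1}(Z)$ holds for every space $Z$ in Theorem~\ref{main}(1).
\item $\BA_{\aleph_1}(Z)$ holds for some space $Z$ in Theorem~\ref{main}(1).
\item $\BA^-_{\aleph_1}(Z)$ holds for every perfect Polish space $Z$.
\item $\BA^-_{\aleph_1}(Z)$ holds for some perfect Polish space $Z$.
\end{enumerate}
All of them follow from $\BA$. In particular, $\BA$ implies
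$\BA_{\aleph_1}(\RR^n)$ for every $n\ge2$.
\end{corollary}

\begin{proof}
Condition (1) says that $\fq>\aleph_1$. So the two parts of
Theorem~\ref{main} give (1)$\Rightarrow$(2) and (5)$\Rightarrow$(1). The
implications (2)$\Rightarrow$(3)$\Rightarrow$(5) and (4)$\Rightarrow$(5) are
trivial. For (1)$\Rightarrow$(4), Lemma~\ref{borel}(1) embeds any
$\aleph_1$-dense subset of $Z$ in $2^\omega$. The closure of the image is a
Cantor set in which the image is $\aleph_1$-dense, so
$\BA_{\aleph_1}(2^\omega)$ applies. Finally, an order isomorphism between
dense subsets of $\RR$ is a homeomorphism, so $\BA$ gives (5) with $Z=\RR$.
\end{proof}

\section{Some examples}

Stepr\=ans and Watson observed that their conjecture would follow if $\BA$
implied $\fp>\aleph_1$. Our proof does not pass through $\fp$, and the first
example shows that the conclusion of the conjecture is strictly weaker than
that inequality.

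\begin{example}
If ZFC is consistent, then it is consistent that $\fp=\aleph_1$ and that
$\BA^+_{\aleph_1}(Z)$ holds for every space $Z$ in Theorem~\ref{main}(1).
\end{example}

\begin{proof}
It is consistent that $\aleph_1=\fp<\fq$, by work of Dow \cite{Do}; see also
Brendle \cite{Br}. Apply Theorem~\ref{main}(1) in such a model.
\end{proof}

Theorem~\ref{main} locates the first failure of $\BA_\kappa(\RR^n)$. We do
not know whether this statement can hold again at some $\kappa>\fq$. For the
version with systems there is no such possibility.

\begin{theorem}
Let $Z$ be as in Theorem~\ref{main}(1). Then $\BA^+_\kappa(Z)$ holds if and
only if $\kappa<\fq$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main} and Lemma~\ref{partition}, the statement holds for
$\kappa<\fq$ and fails for $\kappa=\fq$. Suppose that $\fq<\kappa\le\fc$. The
complement of the union of a $\fq$-system is then $\fc$-dense, so by
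Lemma~\ref{partition} every $\fq$-system can be lengthened to a
$\kappa$-system. Hence $\BA^+_\kappa(Z)$ would imply $\BA^+_\fq(Z)$.
\end{proof}

The last example puts together known observations to show why the line and
manifolds with boundary are missing from Theorem~\ref{main}(1).

\begin{example}
$\BA^+_{\aleph_1}(\RR)$ is false, and $\BA_{\aleph_1}(\RR)$ does not follow
from $\fq>\aleph_1$. If $Z$ is the closed disc, then $\BA_\kappa(Z)$ is false
for every $\kappa$.
\end{example}

\begin{proof}
Choose reals $a_i$ ($i<\omega_1$) which, together with $1$, are linearly
independent over $\QQ$. Let $b_i=a_i$ for even $i$ and $b_i=-a_i$ for odd
$i$. The sets $A_i=a_i+\QQ$ and $B_i=b_i+\QQ$ form two $\aleph_1$-systems.
Suppose that $h(A_i)=B_i$ for all $i$. Each $h(a_i)-b_i$ is rational, so this
difference takes the same value at two even indices, and also at two odd
indices. Then $h$ preserves the order of one pair of points and reverses the
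order of another. So $h$ is not a homeomorphism of $\RR$.

In the model of Abraham and Shelah \cite{AS}, Martin's axiom holds and CH
fails, so $\fq\ge\fp>\aleph_1$. But $\BA$ fails there, and $\BA$ is
equivalent to $\BA_{\aleph_1}(\RR)$ by \cite{SW}. Finally, no homeomorphism
of the disc carries a $\kappa$-dense set that meets the boundary onto one
that does not.
\end{proof}

\end{document}
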